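\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fo}{{\mathfrak o}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\rH}{{\mathrm H}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
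\DeclareMathOperator{\Burn}{Burn}

\begin{document}
\title{Equivariant birational types and twisted forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine exactly how much of the equivariant birational type of an
action of a finite abelian group is retained by its twisted forms.
The proof uses a Burnside volume for families in which the group also acts
on the base. We deduce that an abelian action on a complex threefold is
linearizable if and only if a single twisted form is rational, and we
classify abelian actions on projective space, in every dimension, up to
conjugation in the Cremona group.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec.intro}

Let $k$ be an algebraically closed field of characteristic zero, and let a
finite group $G$ act on a smooth projective variety $X$ over $k$. A
$G$-torsor $T$ over an extension field of $k$ turns $X$ into a variety
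\[ {}^TX:=(X\times T)/G \]
over that field. Since the work of Manin \cite{manin}, equivariant
birational geometry and birational geometry over nonclosed fields have been
developed side by side, and one would like to know whether twisting reduces
the first to the second.

For stable linearizability it does, by a theorem of Duncan and Reichstein
\cite{DR}. Without stabilization it does not: every twist of a linear action
is rational, although linear actions of the same dimension need not be
birational \cite{RY}. Kresch and Tschinkel \cite{KTlin} call two actions
\emph{coarsely birational} when all their twists are birational.

We describe coarse birationality completely when $G$ is abelian. The
description has three ingredients.
\begin{itemize}
\item For a character $\chi$ of $G$, let $\A^1_\chi$ be the affine line with
action through $\chi$.
\item Two $G$-varieties are \emph{gauge equivalent} if they are joined by a
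chain of equivariant birational maps and replacements
\[ Z\times\A^1_\chi\quad\rightsquigarrow\quad Z\times\A^1_{\chi'}. \]
Here $Z$ is any $G$-variety, and no action is required to be faithful.
\item Choose generators $\chi_1,\dots,\chi_r$ of the character group, and let
$G$ act on $k((t_1))\cdots((t_r))$ by $g\cdot t_i=\chi_i(g)t_i$. This defines
a torsor $T_0$ over the field of invariants.
\end{itemize}

\begin{theo}
\label{thm.main}
Let $G$ be a finite abelian group acting on smooth projective irreducible
varieties $X$ and $Y$ over $k$. The following are equivalent.
\begin{itemize}
\item[(i)] $X$ and $Y$ are gauge equivalent.
\item[(ii)] ${}^TX$ and ${}^TY$ are birational for every $G$-torsor $T$ over
every extension field of $k$.
\item[(iii)] ${}^{T_0}X$ and ${}^{T_0}Y$ are birational.
\end{itemize}
Suppose that the action on $X$ is faithful, and is not birational to an
action on $Z\times\A^1_\chi$ with $G$ acting nonfaithfully on $Z$. Then these
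conditions hold if and only if $X$ and $Y$ are $G$-equivariantly birational.
\end{theo}

Outside the stated exception, then, the birational type of one variety over a
nonclosed field is a complete invariant of the action. In particular, it
determines the class of the action in the equivariant Burnside group of
\cite{BnG}. We give two applications.

\begin{theo}
\label{thm.three}
An action of a finite abelian group on a smooth projective irreducible
complex variety $X$ of dimension at most $3$ is linearizable if and only if
${}^{T_0}X$ is rational.
\end{theo}

Combined with \cite{KP}, this decides the linearizability of all abelian
actions on smooth rational Fano threefolds of Picard rank one (Corollary
\ref{cor.fano}).

The second application answers, for abelian groups, the question of when two
actions on $\PP^n$ are conjugate in the Cremona group
\cite[\S 3.2]{KTsurvey}. Such an action has a class in $\rH^2(G,k^\times)$,
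the obstruction to lifting it to a linear representation. Reichstein and
Youssin \cite{RY} classified the actions with trivial class by a
determinant, and Blanc \cite{blanc} treated abelian subgroups for $n=2$.

\begin{theo}
\label{thm.pgl}
Consider two faithful actions of a finite abelian group $G$ on $\PP^n$, with
classes $\alpha\ne0$ and $\alpha'$. They are equivariantly birational if and
only if $\alpha$ and $\alpha'$ generate the same subgroup of
$\rH^2(G,k^\times)$.
\end{theo}

The proof of Theorem \ref{thm.main} lets $t_r,\dots,t_1$ tend to zero in
turn. For non-ruled varieties, a birational map survives such a limit by the
argument of Matsusaka and Mumford \cite{MM}. In general we use the method of
Nicaise--Shinder \cite{NS} and Kontsevich--Tschinkel \cite{KoT}. Its
equivariant form in \cite{BnG} concerns groups acting trivially on the base.
We allow an arbitrary action on the base, and obtain a volume with values in
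the \emph{free} abelian group on gauge equivalence classes (Theorem
\ref{thm.volume}).

The strategy has close precedents. Cavenaghi, Katzarkov and Kontsevich
\cite{CKK} already compare the two kinds of birational geometry by adapting
the specialization of \cite{KoT} to a product family with diagonal action.
Nicaise and Ottem \cite{NO} construct a volume with monodromy action, in a
Grothendieck ring in which linear actions are trivialized. Torsors like $T_0$
are a standard way to detect nontoral abelian subgroups of algebraic groups
\cite{GR}. What appears to be new here is the exact equivalence relation, for
all abelian groups, together with Theorems \ref{thm.three} and
\ref{thm.pgl}.

These results fall short of a comparison for all finite groups. The
equivalence of (i) and (ii) is false for every nonabelian group (Proposition
\ref{prop.nonabelian}), and we have no substitute for it. We also do not know
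whether Theorem \ref{thm.three} holds in dimension $4$ or more.

\section{Preliminaries: algebra}
\label{sec.algebra}

A \emph{virtual $\Sigma$-set}, for a finite group $\Sigma$, is an element of
the Grothendieck group of finite $\Sigma$-sets. By Burnside's theorem, it is
determined by the numbers of fixed points of the subgroups of $\Sigma$.

For a nonempty finite set $I$, let $\Pi_m(I)$ be the set of ordered
partitions of $I$ into $m$ nonempty blocks. These index the
$(m-1)$-dimensional cells in the barycentric subdivision of the open simplex
on $I$. Hence
\begin{equation}
\label{eqn.euler}
\sum_{m\ge1}(-1)^{m-1}|\Pi_m(I)|=(-1)^{|I|-1}.
\end{equation}

\begin{lemm}
\label{lem.partitions}
Let $J$ and $M$ be finite sets, with $J\ne\emptyset$, and let $e$ be an
additional symbol. As virtual $\fS(J)\times\fS(M)$-sets,
\begin{align}
\sum_m(-1)^{m-1}\coprod_{I\subseteq J}\Pi_m(\{e\}\sqcup I\sqcup M)&=0,
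\label{eqn.all}\\
\sum_m(-1)^{m-1}\coprod_{I\subsetneq J}\Pi_m(\{e\}\sqcup I\sqcup M)
&=\sum_m(-1)^{m-1}\Pi_m(J\sqcup M).
\label{eqn.proper}
\end{align}
\end{lemm}

\begin{proof}
Take a subgroup with $a\ge1$ orbits on $J$ and $b$ orbits on $M$. It fixes an
ordered partition exactly when every block is a union of orbits. By
\eqref{eqn.euler}, its number of fixed points on the left side of
\eqref{eqn.all} is
\[ \sum_{i=0}^a\binom ai(-1)^{i+b}=0. \]
Omitting the term $i=a$ leaves $(-1)^{a+b-1}$, which is the number of fixed
points on the right side of \eqref{eqn.proper}.
\end{proof}

When $G$ is abelian, with $\chi_1,\dots,\chi_r$ as in the introduction, put
\begin{equation}
\label{eqn.tower}
K_0:=k,\qquad \fo_i:=K_{i-1}[[t_i]],\qquad K_i:=K_{i-1}((t_i)).
\end{equation}
The group acts on the coefficients, and on $t_i$ through $\chi_i$. The action
on $K_r$ is faithful, and $T_0$ is the torsor $\Spec(K_r)\to\Spec(K_r^G)$.
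The next fact is well known.

\begin{lemm}
\label{lem.points}
Let $G$ be abelian and $W$ a projective $G$-scheme over $k$. Then
${}^{T_0}W$ has a rational point if and only if $W$ has a fixed point.
\end{lemm}

\begin{proof}
A rational point of the twist is an equivariant morphism $\Spec(K_r)\to W$,
and a fixed point gives one. Conversely, an equivariant $K_i$-point extends
uniquely, hence equivariantly, to an $\fo_i$-point. Its reduction is an
equivariant $K_{i-1}$-point. After $r$ steps we have a fixed point.
\end{proof}

\section{Preliminaries: geometry}
\label{sec.geometry}

From now on $G$ is any finite group, unless stated otherwise. A
\emph{$G$-field} is a field $K$ of characteristic zero with an action of $G$,
possibly not faithful. The field $k$ carries the trivial action. A
\emph{$G$-scheme over $K$} is a $K$-scheme with a $G$-action for which the
structure morphism is equivariant, and similarly over rings. It is a
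\emph{$G$-variety} if it is reduced and quasiprojective and $G$ permutes its
irreducible components transitively. We write $X\sim_GY$ if there is an
equivariant birational map over $K$. The projective bundle $\PP(E)$
parametrizes lines in $E$.

Let $\fo$ be a discrete valuation ring with an action of $G$, with fraction
field $K$ and residue field $\kappa$ of characteristic zero. Such a ring is
excellent.

\begin{defi}
A \emph{model} of a $G$-variety $X$ over $K$ is a regular $G$-scheme $\cX$,
flat and projective over $\fo$, with $\cX_K\sim_GX$, whose reduced special
fiber is a normal crossing divisor.
\end{defi}

The divisor need not have simple normal crossings, and $G$ may permute the
branches through a point.

\begin{prop}
\label{prop.models}
Every $G$-variety over $K$ has a model. Any two of its models are joined by a
chain of models, in which each step or its inverse is the blow-up of a
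regular invariant center that has normal crossings with the reduced special
fiber.
\end{prop}

\begin{proof}
Take a flat projective $\fo^G$-scheme with function field $K(X)^G$, and
normalize it in $K(X)$. The result is a flat projective $G$-scheme over
$\fo$. Apply desingularization, and then embedded desingularization of the
special fiber \cite{T1}, \cite{T2}. Both are functorial for regular morphisms
of quasi-excellent schemes of characteristic zero. They are therefore
$G$-equivariant, even though $G$ does not act $\fo$-linearly.

The same procedure, applied to the closure of a graph, shows that two models
are dominated by a third. So consider an equivariant birational morphism of
models $\cX'\to\cX$. It is the blow-up of an ideal, which we may replace by
the product of its translates. The weak factorization theorem of Abramovich
and Temkin \cite{AT}, with the reduced special fibers as boundaries, gives
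the required chain. It is equivariant because their factorization is
functorial for regular surjective morphisms.
\end{proof}

\section{Gauge equivalence}
\label{sec.gauge}

\begin{defi}
\label{defn.gauge}
\emph{Gauge equivalence} of $G$-varieties over a $G$-field $K$ is the
equivalence relation $\approx$ generated by $\sim_G$ and by
\[ L\approx Z\times\A^1, \]
where $L$ is the total space of a $G$-line bundle on a $G$-variety $Z$, and
the coordinate on $\A^1$ is invariant. We let
\[ \Burn^{\approx}_{n,K}(G) \]
be the free abelian group on the classes of dimension $n$.
\end{defi}

A reduced quasiprojective $G$-scheme $X$ of pure dimension $n$ has a class
$[X]$ in this group, the sum of the classes of the orbits of its components.

\begin{lemm}
\label{lem.bundles}
Let $E$ and $E'$ be $G$-vector bundles on a $G$-variety $S$, with $E$ of
positive rank, and let $L$ be a $G$-line bundle on $S$. Then
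\begin{itemize}
\item[(i)] $E'\otimes L\approx E'$;
\item[(ii)] $\PP(E\oplus E')\approx\PP(E)\times_SE'$.
\end{itemize}
\end{lemm}

\begin{proof}
Both statements are trivial if $E'$ has rank zero. Otherwise, each side of
(i) is equivariantly birational to its tautological line bundle over
$\PP(E'\otimes L)=\PP(E')$. For (ii), the complement of $\PP(E')$ in
$\PP(E\oplus E')$ is the total space of $E'\otimes\cO(1)$ over $\PP(E)$, and
(i) applies.
\end{proof}

For abelian groups, Definition \ref{defn.gauge} agrees with the definition in
the introduction, by the next lemma.

\begin{lemm}
\label{lem.characters}
Let $G$ be abelian, $Z$ an irreducible $G$-variety over $k$, and $H$ the
kernel of the action on $Z$. Every $G$-line bundle on $Z$ is equivariantly
birational, over $Z$, to some $Z\times\A^1_\chi$. The equivariant birational
type of $Z\times\A^1_\chi$ over $Z$ depends only on $\chi|_H$.
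\end{lemm}

\begin{proof}
The group $H$ acts on a $G$-line bundle $L$ by roots of unity in $k(Z)$, that
is, through a character. Let $\chi$ be any extension of this character to
$G$. Then $L\otimes\chi^{-1}$ is a $G/H$-line bundle. Since $G/H$ acts
faithfully on $k(Z)$, Hilbert's Theorem 90 provides a nonzero invariant
rational section.
\end{proof}

An \emph{invariant place} of an irreducible $G$-variety $X$ over $k$ is a
$G$-stable valuation ring of $k(X)$ that contains $k$ and has residue field
$k$. If $X$ is projective, the center of such a place is a fixed point.

\begin{lemm}
\label{lem.places}
A $G$-line bundle on an irreducible $G$-variety $Z$ over $k$ has an invariant
place if and only if $Z$ has one. In particular, the existence of an
invariant place depends only on the gauge equivalence class.
\end{lemm}

\begin{proof}
In one direction, restrict the place to $k(Z)$. In the other, compose the
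valuation along the zero-section with the place of $Z$.
\end{proof}

\section{Specialization}
\label{sec.specialization}

We keep the notation $\fo$, $K$, $\kappa$ of Section \ref{sec.geometry}. Let
$\cX$ be a model of an $n$-dimensional $G$-variety, with reduced special
fiber $D$. Let $D_s\subseteq D$ be the locus where exactly $s$ branches meet.
It is regular and locally closed, of codimension $s$ in $\cX$. The ordered
partitions of the set of branches into $m$ blocks form a finite \'etale
$G$-equivariant cover
\[ D_{s,m}\to D_s. \]

\begin{defi}
The \emph{volume} of $\cX$ is
\begin{equation}
\label{eqn.volume}
\rho(\cX):=\sum_{1\le m\le s}(-1)^{m-1}
\big[D_{s,m}\times_{D_s}\PP(\cN_{D_s/\cX})\big]
\in\Burn^{\approx}_{n,\kappa}(G).
\end{equation}
\end{defi}

\begin{prop}
\label{prop.blowup}
Let $\cX'\to\cX$ be the blow-up of a regular invariant center $Z$ that has
normal crossings with $D$. Then $\rho(\cX')=\rho(\cX)$.
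\end{prop}

\begin{proof}
We may assume that all components of $Z$ have codimension at least $2$. Let
$D'$ be the reduced special fiber of $\cX'$. The sum \eqref{eqn.volume}
splits according to the orbits of generic points of the strata $D_s$. The
generic points outside $Z$ correspond to the generic points of strata of
$D'$ that do not lie over $Z$, and they contribute equally to the two
volumes.

To compare the other contributions, stratify $Z\cap D$ by the number of
branches of $D$ that locally contain $Z$ and the number that do not. Let $W$
be an orbit of connected components of a stratum. \'Etale locally along $W$
there are finite sets $J$ and $M$, and part of a regular system of
parameters $(x_j)_{j\in J\sqcup M}$, $y_1,\dots,y_c$, such that
\begin{gather*}
D=\Big\{\prod_{j\in J\sqcup M}x_j=0\Big\},\qquad
Z=\{x_j=0\ (j\in J),\ y_1=\dots=y_c=0\},\\
W=Z\cap\{x_j=0\ (j\in M)\}.
\end{gather*}
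If $J=\emptyset$, the exceptional divisor is not contained in $D'$ near $W$.
No stratum of $D$ or $D'$ then has a generic point in or over $W$, and there
is nothing to compare. So suppose $J\ne\emptyset$.

The labelings of the branches by $J\sqcup M$ form a torsor over $W$ under
$\Sigma:=\fS(J)\times\fS(M)$, with a commuting action of $G$. Thus a finite
$\Sigma$-set $Q$ determines an equivariant finite \'etale cover $W_Q\to W$.
The rule
\[ \phi(Q):=\big[W_Q\times_W\PP(\cN_{W/\cX})\big] \]
extends additively to virtual $\Sigma$-sets. The contribution of $W$ to
$\rho(\cX)$ is zero if $c>0$, and is
\begin{equation}
\label{eqn.old}
\sum_m(-1)^{m-1}\phi\big(\Pi_m(J\sqcup M)\big)
\end{equation}
if $c=0$.

A point of $\cX'$ over $W$ lies on the exceptional branch $e$, on all
branches indexed by $M$, and on the proper transforms of the branches indexed
by some $I\subseteq J$. Let $A_I$ be the normal bundle of $W$ in the
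intersection of the branches indexed by $I\sqcup M$. It has rank
$c+|J|-|I|$. The points with a given $I$ form a dense open subset of
$\PP(A_I)$, and this subset is open in a stratum of $D'$. Every $I$ occurs,
except $I=J$ when $c=0$.

Put
\[ Q_m:=\coprod_I\Pi_m(\{e\}\sqcup I\sqcup M), \]
where $I$ runs over the subsets that occur. Let $S$ be an orbit of components
of $W_{Q_m}$. On $S$ the set of branches $I$ is specified. So we have
$G$-vector bundles $A_I$, $N_I$ and $N_M$ on $S$, the last two being the sums
of the normal line bundles of the indicated branches. They fit into an
equivariant exact sequence
\begin{equation}
\label{eqn.sequence}
0\to A_I\to\cN_{W/\cX}|_S\to N_I\oplus N_M\to0.
\end{equation}
The normal bundle in $\cX'$ of the corresponding stratum is the restriction
of
\[ \cO(-1)\oplus(N_I\otimes\cO(1))\oplus N_M \]
from $\PP(A_I)$. Let $P$ be the projectivization of this bundle. Then $S$
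contributes $(-1)^{m-1}[P]$ to $\rho(\cX')$.

By Lemma \ref{lem.bundles}(ii), $P$ is gauge equivalent to the total space of
$(N_I\otimes\cO(1))\oplus N_M$ over $\PP(A_I)$. Lemma \ref{lem.bundles}(i),
applied over $\PP(A_I)\times_SN_M$, removes the factor $\cO(1)$. Using (ii)
once more, we get
\[ P\approx\PP(A_I)\times_S(N_I\oplus N_M)
\approx\PP(A_I\oplus N_I\oplus N_M). \]
The sequence \eqref{eqn.sequence} splits at the generic points of $S$, and
averaging over $G$ makes the splitting equivariant. Hence
\[ P\approx S\times_W\PP(\cN_{W/\cX}). \]

The contribution to $\rho(\cX')$ from points over $W$ is therefore
\[ \sum_m(-1)^{m-1}\phi(Q_m). \]
If $c>0$, it vanishes by \eqref{eqn.all}. If $c=0$, it equals
\eqref{eqn.old} by \eqref{eqn.proper}.
\end{proof}

\begin{theo}
\label{thm.volume}
There is a homomorphism
\[ \rho\colon\Burn^{\approx}_{n,K}(G)\to\Burn^{\approx}_{n,\kappa}(G) \]
such that $\rho([X])=\rho(\cX)$ for every model $\cX$ of a $G$-variety $X$.
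\end{theo}

\begin{proof}
By Propositions \ref{prop.models} and \ref{prop.blowup}, $\rho(\cX)$ depends
only on the equivariant birational type of $X$. It remains to show that its
value on a $G$-line bundle $L$ over a $G$-variety $Z$ does not depend on $L$.

Let $\cZ$ be a model of $Z$. The translates of a generically nonzero rational
section of $L$ generate a $G$-stable coherent $\cO_{\cZ}$-module of rank one.
Its double dual $\cL$ is a $G$-line bundle, because $\cZ$ is regular. Then
$\PP(\cL\oplus\cO)$ is a model of $L$. It is smooth over $\cZ$, so each term
of its volume is obtained from the corresponding term $[P]$ of $\rho(\cZ)$ by
pulling back the $\PP^1$-bundle. This pullback is equivariantly birational to
a line bundle over $P$. Its class is thus $[P\times\A^1]$, whatever $L$ may
be.
\end{proof}

\begin{coro}
\label{cor.specialize}
Let $\cX$ and $\cY$ be smooth projective $G$-schemes over $\fo$ with
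geometrically irreducible fibers. If the generic fibers are gauge equivalent
over $K$, then the special fibers are gauge equivalent over $\kappa$.
\end{coro}

\begin{proof}
Only $s=m=1$ occurs in \eqref{eqn.volume}, so $[\cX_\kappa]=[\cY_\kappa]$.
Both sides are basis elements of a free abelian group.
\end{proof}

\section{Twisted forms}
\label{sec.twists}

In this section and the next, $G$ is abelian. We call a faithful action on an
irreducible variety over $k$ \emph{exceptional} if it is birational to an
action on $Z\times\A^1_\chi$ with $G$ acting nonfaithfully on $Z$.

\begin{proof}[Proof of Theorem \ref{thm.main}]
Twisting takes equivariant birational maps to birational maps. By descent, it
takes a $G$-line bundle on $Z$ to a line bundle on ${}^TZ$, which is
birational to ${}^TZ\times\A^1$. So (i) implies (ii), and (ii) clearly
implies (iii).

Assume (iii). Base change from $K_r^G$ to $K_r$ gives
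$X_{K_r}\sim_GY_{K_r}$, for the diagonal actions. Corollary
\ref{cor.specialize}, applied to the constant families over the ring $\fo_i$
of \eqref{eqn.tower}, shows that
\[ X_{K_i}\approx Y_{K_i}\quad\Longrightarrow\quad
X_{K_{i-1}}\approx Y_{K_{i-1}}. \]
Descending induction on $i$ gives (i).

Finally, suppose that $X$ is faithful and not exceptional. If $X$ is
equivariantly birational to a $G$-line bundle over some $Z$, then $G$ acts
faithfully on $Z$, by Lemma \ref{lem.characters}. By the same lemma, all
$G$-line bundles on $Z$ are then equivariantly birational to each other.
Hence no step in a chain of gauge equivalences can leave the equivariant
birational type of $X$.
\end{proof}

The exception can often be excluded by inspecting fixed loci.

\begin{coro}
\label{cor.fixed}
Let $X$ and $Y$ be as in Theorem \ref{thm.main}. Suppose that for every
$h\ne1$ in $G$, no irreducible component of the fixed locus $X^h$ is
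$G$-stable. Then, for every $m\ge0$,
\[ X\times\PP^m\sim_GY\times\PP^m \]
if and only if ${}^{T_0}X\times\PP^m$ and ${}^{T_0}Y\times\PP^m$ are
birational. Here $G$ acts trivially on $\PP^m$.
\end{coro}

\begin{proof}
The hypothesis implies that the action is faithful, and it passes to
$X\times\PP^m$. So it suffices to show that $X$ is not exceptional. Otherwise
there is an equivariant rational map $Z\times\A^1_\chi\dashrightarrow X$,
where we may take $Z$ smooth, and some $h\ne1$ acts trivially on $Z$. The map
is defined at the generic point of $Z\times\{0\}$. The closure of the image
of that point is irreducible, $G$-stable and contained in $X^h$. As $X^h$ is
smooth, exactly one of its components contains this closure. That component
is $G$-stable, a contradiction.
\end{proof}

\begin{coro}
Let $G$ have prime order and act faithfully on a smooth projective
irreducible variety $X$. Then ${}^{T_0}X$ is birational to the trivial twist
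of $X$ if and only if $X\sim_GZ\times\A^1_\chi$ for some $\chi$ and some $Z$
with trivial action.
\end{coro}

\begin{proof}
Apply Theorem \ref{thm.main}, taking for $Y$ the variety $X$ with the trivial
action.
\end{proof}

\section{Linear and projective actions}
\label{sec.linear}

An action is \emph{linearizable} if it is birational to the action on
$\PP(V)$ for a linear representation $V$. For abelian $G$, this means that it
is birational to a product of lines $\A^1_\chi$. We use three known facts
about smooth projective rational complex surfaces $Z$.
\begin{itemize}
\item[(a)] If a group $C$ of prime order acts faithfully on $Z$ and fixes a
curve of positive genus pointwise, then $\rH^1(C,\Pic(Z))\ne0$, and the
action on $Z\times\PP^1$ is not linearizable \cite{BP}.
\item[(b)] Suppose that a finite abelian group acts faithfully on $Z$, and
that no nontrivial element fixes a curve of positive genus pointwise. Then
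the action is birational to one on $\PP^2$, to one on $\PP^1\times\PP^1$, or
to that of a particular group $Cs_{24}\cong\Z/2\times\Z/4$
\cite[Thm.\ 5]{blanc}.
\item[(c)] The action of $Cs_{24}$ has no fixed point
\cite[\S 4.2]{KTsurvey}.
\end{itemize}

\begin{lemm}
\label{lem.cancel}
Let $Z$ be an irreducible complex $G$-variety of dimension at most $2$. If
$Z\times\A^1_\chi$ is linearizable for some $\chi$, then so is $Z$.
\end{lemm}

\begin{proof}
We may take $Z$ smooth and projective. It is unirational, hence rational.
A product of lines has an invariant place, so $Z$ has one by Lemma
\ref{lem.places}. Thus every projective $G$-variety birational to $Z$ has a
fixed point. An action on a projective space with a fixed point lifts to a
linear representation. This settles the case $\dim(Z)\le1$.

Let $\dim(Z)=2$, let $H$ be the kernel of the action on $Z$, and put
$A:=G/H$. The quotient of $Z\times\A^1_\chi$ by $H$ is an $A$-line bundle on
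$Z$, so it is $A$-birational to $Z\times\PP^1$. The quotient of a product of
lines by $H$ contains a dense torus on which $A$ acts by translations, so it
is linearizable. Hence the action of $A$ on $Z\times\PP^1$ is linearizable.

By (a), no nontrivial element of $A$ fixes a curve of positive genus
pointwise. By (b) and (c), we may assume that $Z$ is $\PP^2$ or
$\PP^1\times\PP^1$, with a fixed point. The first case was treated above. In
the second, remove the two rulings through the fixed point. What remains is
$\A^2$, with a finite group of affine transformations. This group is linear
once the origin is placed at the barycenter of an orbit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.three}]
A product of lines is gauge equivalent to a trivial action, so its twists are
rational. Conversely, if ${}^{T_0}X$ is rational, then by Theorem
\ref{thm.main}, $X$ is gauge equivalent to $\PP^n$ with the trivial action.
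For $n\le3$, Lemma \ref{lem.cancel} shows that each replacement of
$Z\times\A^1_\chi$ by $Z\times\A^1_{\chi'}$ preserves linearizability.
\end{proof}

Let $V_d$ denote a smooth del Pezzo threefold of degree $d$, and $X_d$ a
smooth prime Fano threefold of degree $d$. For such a threefold $X$, let
$F_j(X)$ be the Hilbert scheme of subschemes with Hilbert polynomial $jt+1$,
with respect to the ample generator of the Picard group.

\begin{coro}
\label{cor.fano}
Let a finite abelian group act on a complex threefold $X$.
\begin{itemize}
\item[(i)] If $X$ is $\PP^3$, a smooth quadric, $V_5$, $X_{12}$ or $X_{22}$,
then the action is linearizable if and only if it has a fixed point.
\item[(ii)] If $X$ is $V_4$, $X_{18}$ or $X_{16}$, put $j=1$, $2$ or $3$,
respectively. Then the action is linearizable if and only if it has fixed
points on both $X$ and $F_j(X)$.
\end{itemize}
\end{coro}

\begin{proof}
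By \cite[Thm.\ 1.1]{KP}, a form of $X$ over a field of characteristic zero is
rational exactly when it has a rational point and, in case (ii), its Hilbert
scheme $F_j$ has one too. Hilbert schemes commute with twisting. Now apply
Theorem \ref{thm.three} and Lemma \ref{lem.points}.
\end{proof}

For Theorem \ref{thm.pgl} we need a theorem of Roquette \cite{roquette}. Let
$B$ and $B'$ be central simple algebras of the same degree $d$ over a field
$F$, generating the same subgroup of $\Br(F)$. If $B$ contains a Galois field
extension of $F$ of degree $d$ with solvable group, then the Severi--Brauer
varieties of $B$ and $B'$ are birational.

\begin{proof}[Proof of Theorem \ref{thm.pgl}]
The subgroup $\langle\alpha\rangle$ is the Amitsur group of the action, which
is an equivariant birational invariant \cite{BCDP}. This proves necessity.

Conversely, suppose $\langle\alpha\rangle=\langle\alpha'\rangle$, and write
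the two actions as $\PP(V)$ and $\PP(V')$. Taking commutators identifies
$\rH^2(G,k^\times)$ with the group of alternating pairings on $G$. So
$\alpha$ and $\alpha'$ have the same radical $R$. They come from
nondegenerate classes on $A:=G/R$, which again generate the same subgroup. We
have $|A|=d^2$ with $d\ge2$. Let $U$ and $U'$ be irreducible projective
representations of $A$ with these classes. They have dimension $d$, and $A$
acts faithfully on $\PP(U)$ and $\PP(U')$.

\smallskip
\noindent
\emph{Step 1: $\PP(U)\sim_A\PP(U')$.}
Let $T_0$ now be the torsor for the group $A$, given by a Galois extension
$K/F$. The twists of $\PP(U)$ and $\PP(U')$ are the Severi--Brauer varieties
of algebras $B$ and $B'$ of degree $d$, where
\[ B=(\End(U)\otimes K)^A. \]
Their classes are the images of the two classes in $\rH^2(A,k^\times)$, so
they generate the same subgroup of $\Br(F)$.

A maximal isotropic subgroup $A_0\subset A$ has order $d$. It decomposes $U$
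into $d$ eigenlines, which $A/A_0$ permutes simply transitively. Twisting the
corresponding diagonal subalgebra of $\End(U)$ gives a subfield of $B$
isomorphic to $K^{A_0}$, an abelian extension of $F$ of degree $d$. By
Roquette's theorem, the two twists are birational.

For $a\ne1$, the components of $\PP(U)^a$ are proper linear subspaces. None
is $A$-stable, since $U$ is irreducible. Corollary \ref{cor.fixed} now gives
$\PP(U)\sim_A\PP(U')$.

\smallskip
\noindent
\emph{Step 2: reduction to a product.}
Use for $V$ the cocycle inflated from $U$. Then $\Hom(U,V)$ is a linear
representation of $G$, hence a sum of characters, and
$U\otimes\Hom(U,V)\to V$ is surjective. After tensoring $V$ with a character,
we obtain
\[ V=U\oplus\bigoplus_{i=1}^mU\otimes\psi_i,\qquad n+1=d(m+1). \]
Since the action on $\PP(V)$ is faithful, the restrictions of
$\psi_1,\dots,\psi_m$ generate the character group of $R$.

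Projection to $\PP(U)$ identifies $\PP(V)$ birationally with the total space
of $\bigoplus_iU\otimes\cO(1)\otimes\psi_i$. Here $U\otimes\cO(1)$ is an
$A$-vector bundle, and by Galois descent it has a basis of invariant rational
sections. Hence
\[ \PP(V)\sim_G\PP(U)\times\prod_{i=1}^m(\A^1_{\psi_i})^d. \]
By Step 1, $\PP(V')$ has the same description, with the same $U$ and $m$ and
with other characters $\psi'_1,\dots,\psi'_m$.

\smallskip
\noindent
\emph{Step 3: changing the characters.}
By Lemma \ref{lem.characters}, only the restrictions to $R$ of the $md$
characters matter. Monomial substitutions allow us to permute them, and to
multiply one of them by a power of another. Write $\psi$ and $\psi'$ for the
two $m$-tuples of restrictions, and $1$ for the trivial $m$-tuple. Each of
$\psi$ and $\psi'$ generates the character group of $R$, and $d\ge2$. So such
substitutions give
\[
(\psi,\dots,\psi)\to(\psi,1,\dots,1)\to(\psi,\psi',1,\dots,1)
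\to(1,\psi',1,\dots,1)\to(\psi',\dots,\psi').
\]
Therefore $\PP(V)\sim_G\PP(V')$.
\end{proof}

\section{Comparisons}
\label{sec.comparisons}

Suppose that the reduced special fiber of a model is a simple normal crossing
divisor $E_1\cup\dots\cup E_\ell$, with each $E_i$ regular and invariant.
Then the covers $D_{s,m}$ are equivariantly trivial. By Lemma
\ref{lem.bundles} and \eqref{eqn.euler}, the volume becomes
\[
\sum_{\emptyset\ne I\subseteq\{1,\dots,\ell\}}(-1)^{|I|-1}
\Big[\Big(\bigcap_{i\in I}E_i\Big)\times\A^{|I|-1}\Big].
\]
For trivial $G$ this is the formula of \cite{KoT}.

When $G$ acts trivially on $\fo$, the volume of \cite{BnG} shows that
equivariant birational types themselves specialize. When $G$ acts on $\fo$,
they do not. For $\fo=k[[t]]$ with $g\cdot t=\chi(g)t$, rescaling the
coordinate by a power of $t$ identifies $\A^1_\chi$ with $\A^1$ over
$k((t))$. Theorem \ref{thm.main} says that, for abelian groups, such
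rescalings account for everything that twisting forgets. This property
characterizes abelian groups.

\begin{prop}
\label{prop.nonabelian}
For every nonabelian finite group $G$, there are smooth projective
irreducible $G$-varieties over $k$ that are coarsely birational but not gauge
equivalent in the sense of Definition \ref{defn.gauge}.
\end{prop}

\begin{proof}
Let $V$ be an irreducible representation of dimension $n+1\ge2$. Every twist
of $\PP(V)$ is a projective space, so $\PP(V)$ is coarsely birational to
$\PP^n$ with the trivial action. The latter has an invariant place. The
former has none, because it has no fixed point. Lemma \ref{lem.places}
concludes the proof.
\end{proof}

\begin{rema}
The bound on the dimension in Theorem \ref{thm.three} enters only through
Lemma \ref{lem.cancel}. Some cancellation statement is needed there. Suppose
that $Z$ is a non-ruled variety of positive dimension with trivial action,
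that $Z\times\PP^1$ is rational, and that $\chi\ne1$. Then all twists of
$Z\times\A^1_\chi$ are rational. But the action is not linearizable. Indeed,
the fixed divisor $Z\times\{0\}$ is not ruled, so it cannot be contracted by a
birational map to $\PP(V)$, while every fixed divisor in $\PP(V)$ is a
hyperplane.
\end{rema}

\end{document}
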